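# Herrero's problem on every Banach space, and weak sequential hypercyclicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable infinite-dimensional Banach space supports a hypercyclic operator that fails the Hypercyclicity Criterion. It also supports a weakly hypercyclic operator that is not supercyclic. Both can be taken to be nuclear perturbations of the identity. Among separable infinite-dimensional Fréchet spaces, the space of all sequences is the only exception. On Hilbert space we construct a weakly sequentially hypercyclic operator that is not hypercyclic, answering a question of Bès, Chan and Sanders. We also solve Herrero's problem for representations of second countable locally compact abelian groups.

## 1. Introduction

The scalar field is $\mathbb K=\mathbb R$ or $\mathbb C$. An operator $T$ is *hypercyclic* if some orbit $\{T^nx:n\ge0\}$ is dense, and *weakly mixing* if $T\oplus T$ is hypercyclic. It is *$\Gamma$-supercyclic* if some set $\{\lambda T^nx:\lambda\in\Gamma,\ n\ge0\}$ is dense, and *supercyclic* if this holds for $\Gamma=\mathbb K$. It is *weakly hypercyclic* if some orbit is weakly dense.

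Abbar and Kuznetsova [AK] characterized $\Gamma$-supercyclicity for families of translations on weighted $L^p$-spaces over locally compact groups. For translations, one dense orbit forces a dense orbit in every finite direct sum, and only the moduli of the scalars in $\Gamma$ matter. For weighted shifts it is also known that a weakly sequentially dense orbit forces hypercyclicity [BCS, S1]. We study these principles for general operators.

### Herrero's problem

Herrero asked whether every hypercyclic operator is weakly mixing. By [BeP], this is the same as asking whether the Hypercyclicity Criterion is necessary. The known counterexamples are as follows.

- De la Rosa and Read [DR] gave one on a specially built space.
- Bayart and Matheron [BM] gave one on each Banach space having a normalized unconditional basis with bounded forward shift. This includes $c_0$ and $\ell^p$, and they treated several other classical spaces.
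- Shkarin [S2] gave one with spectrum $\{1\}$ on a specially built Banach algebra.

To my knowledge, it has remained open whether Herrero's question has a positive answer on *some* separable infinite-dimensional Banach space. A natural candidate is the Argyros–Haydon space [AH], where every operator is a scalar plus a compact operator. We show that there is no such space.

**Theorem A.** *Let $X$ be a separable infinite-dimensional Fréchet space not isomorphic to $\mathbb K^{\mathbb N}$. There is an operator $B$ on $X$ such that $I+B$ and $e^B$ are hypercyclic and $B$ is $(0,\infty)$-supercyclic, but $g(B)\oplus g(B)$ is not cyclic for any entire function $g$. If $X$ is a Banach space, $B$ can be taken quasinilpotent and nuclear, with arbitrarily small nuclear norm.*

Entire functions have Taylor coefficients in $\mathbb K$, and the series defining $g(B)$ converge for our operators.

### Weak hypercyclicity

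Chan and Sanders [CS] found weakly hypercyclic, non-hypercyclic bilateral shifts on $\ell^p$ for $p\ge2$. Shkarin [S1] showed that no such shifts exist for $p<2$. He also showed that weakly hypercyclic, non-supercyclic bilateral shifts exist exactly when $p>2$.

Bès, Chan and Sanders [BCS] asked whether $T$ must be hypercyclic if every vector is the weak limit of a *sequence* taken from one fixed orbit. They proved this for bilateral shifts. The question is restated in [S1, §6] and, to my knowledge, has remained open on all Banach spaces. The answer is no, even on Hilbert space.

**Theorem B.** *Let $1<p\le2$. There are an invertible operator $T$ on $\ell^p$, arbitrarily close to $I$, and a vector $x$ such that every vector of $\ell^p$ is the weak limit of a subsequence of $(T^nx)$, but $T$ is not supercyclic. In particular, $T$ is not hypercyclic.*

This is impossible on $\ell^1$ by Schur's theorem. If we ask only for weak density, examples exist on every space.

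**Theorem C.** *Let $X$ be as in Theorem A. There is an operator $B$ on $X$ such that $e^B$ is weakly hypercyclic but not supercyclic, while $I+B$ and $\exp(e^B-I)$ are hypercyclic. If $X$ is a Banach space, $B$ can be taken quasinilpotent and nuclear, with arbitrarily small nuclear norm.*

Shkarin [S3, Question 6.8] asked whether, for quasinilpotent $Q$, hypercyclicity of $I+Q$ is equivalent to that of $e^Q$. Taking $Q=B$ and $Q=e^B-I$ shows that both implications fail.

**Corollary.** *For a separable infinite-dimensional Fréchet space $X$, the following are equivalent:*

1. *every hypercyclic operator on $X$ is weakly mixing;*
2. *every weakly hypercyclic operator on $X$ is hypercyclic;*
3. *$X$ is isomorphic to $\mathbb K^{\mathbb N}$.*

### Groups and scalars

The last two results return to the two principles found in [AK].

**Theorem D.** *For a second countable locally compact abelian group $G$, the following are equivalent:*

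1. *whenever a strongly continuous representation $\pi$ of $G$ on a separable Banach space has a dense orbit, so does $\pi\oplus\pi$;*
2. *the set $\{g^2:g\in G\}$ is relatively compact.*

*If (2) fails, there is a counterexample on Hilbert space.*

When $T^*$ has no eigenvalues, supercyclicity is equivalent to $(0,\infty)$-supercyclicity [LM]. Charpentier, Ernst and Menet [CEM, Question 3] asked which sets $\Gamma$ give such an equivalence. We do not characterize these sets, but we show that no condition on $|\Gamma|=\{|\lambda|:\lambda\in\Gamma\}$ is sufficient.

**Theorem E.** *Let $X$ be a complex Banach space and $B$ the operator constructed for Theorem A. Then $B^*$ has no eigenvalues. For each $0<\eta\le1/4$ there are nonzero scalars $\lambda_n$ with $|\lambda_n|\le\eta|\lambda_{n+1}|$ such that $B$ is not $\Gamma$-supercyclic for*
$$\Gamma=\mathbb C\setminus\bigcup_n\{\lambda:|\lambda-\lambda_n|\le\eta|\lambda_n|\}.$$
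*Yet $|\Gamma|=[0,\infty)$, so $B$ is $|\Gamma|$-supercyclic.*

### Method

We construct operators that are symmetric or skew-symmetric for a bilinear form. Symmetry prevents weak mixing, an obstruction that goes back to [DR, BM]. Skew-symmetry makes $e^B$ preserve quadratic forms, which prevents norm density but allows weak density.

The operators are limits of finite nilpotent matrices. The main new step (Lemmas 2 and 3) sends an orbit near prescribed targets by an arbitrarily small perturbation that keeps the symmetry. The number of added dimensions does not depend on the size of the perturbation, so we may measure that size in any norm.

Lemma 1 develops the mechanism behind Salas's theorem on the identity plus a backward shift [Sa]; compare [BMPS]. Truncated polynomial algebras are also used in [S2]. The transfer from $\ell^1$ to other spaces follows [An, Be, BoP].

## 2. An interpolation lemma

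Let $R=\mathbb K[[z]]$. Let $\mathcal D_n$ be the $n$-dimensional space of linear functionals on $R$ that vanish on $z^nR$, and put $\mathcal D=\bigcup_n\mathcal D_n$. The ring $R$ acts on each $\mathcal D_n$ by $(g\varphi)(h)=\varphi(gh)$.

A *family* is a sequence $(\varphi_t)_{t=1,2,\dots}$ contained in a single $\mathcal D_n$. Boundedness, and convergence as $t\to\infty$, refer to that finite-dimensional space.

**Lemma 1.** *Let $f_0,\dots,f_m\in zR$ be distinct and let $\psi_0,\dots,\psi_m\in\mathcal D$. There is a family $(\varphi_t)$ such that $e^{tf_l}\varphi_t\to\psi_l$ for every $l$.*

*Proof.* For an integer $r\ge1$, call a family $(\xi_t)$ *$r$-small* if
$$\xi_t(z^j)=o\big(t^{-j/(r+1)}\big)\qquad\text{for all }j\ge0.$$
Such a family tends to $0$. It remains $r$-small after multiplication by $e^{th}$ with $h\in z^{r+1}R$. Indeed, the coefficient of $z^k$ in $e^{th}$ is $O(t^{k/(r+1)})$, and only finitely many $k$ matter.

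*Claim.* Let $(\theta_t)$ be a bounded family and let $a_1,\dots,a_s$ be distinct nonzero scalars. There is a family $(\varphi_t)$ such that $\varphi_t-\theta_t$ and all the $e^{ta_lz^r}\varphi_t$ are $r$-small.

Suppose $\theta_t\in\mathcal D_d$. Put $a_0=0$, and choose $k$ so that $n=rk>d(r+1)$. The functions $u^je^{a_lu}$, for $0\le j<k$ and $0\le l\le s$, form a basis of solutions of a constant-coefficient differential equation of order $(s+1)k$. Hence their Taylor series form a basis modulo $u^{(s+1)k}$. Putting $u=w^r$ and sorting exponents modulo $r$, we see that
$$w^je^{a_lw^r}\qquad(0\le j<n,\ 0\le l\le s)$$
is a basis of $\mathbb K[[w]]$ modulo $w^{(s+1)n}$.

Set $w=t^{1/r}z$, and define $\varphi_t\in\mathcal D_{(s+1)n}$ by
$$\varphi_t(w^j)=\theta_t(w^j),\qquad \varphi_t(w^je^{a_lw^r})=0\qquad(j<n,\ l\ge1).$$
These values are $O(t^{d/r})$. Modulo $w^{(s+1)n}$, any fixed series in $w$ is a combination of the basis with coefficients independent of $t$. Therefore
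$$\varphi_t(z^je^{ta_lz^r})=O\big(t^{(d-j)/r}\big)\qquad(j\ge0,\ 0\le l\le s).$$
For $j\ge n$ this is $o(t^{-j/(r+1)})$, and $\theta_t(z^j)=0$. For $j<n$ the quantities to be estimated vanish. This proves the claim.

By linearity and relabelling, it suffices to prove the lemma when $\psi_l=0$ for $l\ge1$. Replacing $f_l$ by $f_l-f_0$ and $\varphi_t$ by $e^{tf_0}\varphi_t$, we may also assume $f_0=0$.

We use downward induction on the order of vanishing $r$. Suppose that $\theta_t\to\psi_0$, and that $e^{tf_l}\theta_t\to0$ for each $l\ge1$ such that $f_l$ has order greater than $r$. For large $r$, the constant family $\psi_0$ has this property. Apply the claim to the distinct leading coefficients of those $f_l$ that have order $r$. Then $\varphi_t\to\psi_0$.

If $f_l$ has order greater than $r$, then $e^{tf_l}(\varphi_t-\theta_t)$ is $r$-small. If $f_l=az^r+h$ with $a\ne0$ and $h\in z^{r+1}R$, then $e^{tf_l}\varphi_t=e^{th}e^{taz^r}\varphi_t$ is $r$-small. In both cases $e^{tf_l}\varphi_t\to0$. The step $r=1$ completes the proof. ∎

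## 3. Finite-dimensional models

Fix $\kappa\in\{1,-1\}$. Put $f^*(z)=f(\kappa z)$ and $\varphi^*(f)=\varphi(f^*)$, so that $(g\varphi)^*=g^*\varphi^*$.

A *model* of size $d\ge0$ consists of signs $\sigma_1,\dots,\sigma_d\in\{1,-1\}$ and a nilpotent $d\times d$ matrix $N$ such that
$$[Nx,y]=\kappa[x,Ny],\qquad\text{where }[x,y]=\sum_i\sigma_ix_iy_i .$$
When $\mathbb K=\mathbb C$, all signs are taken equal to $1$. The form is bilinear in both cases.

An *extension* of a model is any model of size $d'\ge d$ whose first $d$ signs are the given ones. No relation between the two matrices is required. We compare vectors and matrices of different sizes by padding them with zeros. Padding a model with zeros gives an extension of it.

Fix weights $w_j\ge1$, and put
$$\|A\|_w=\sum_{i,j}w_j|a_{ij}|$$
for a finite or infinite matrix $A=(a_{ij})$. This dominates the operator norm on every $\ell^p$.

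For vectors $u,v$ in a model of size $d$, define $\mu(u,v)\in\mathcal D_d$ by
$$\mu(u,v)(f)=[f(N)u,v].$$
Then $\mu(u,v)^*=\mu(v,u)$ and $\mu(u,v)(fh^*)=[f(N)u,h(N)v]$.

**Lemma 2.** *Let $N$ be a model of size $d$. Let $Z$ be a nilpotent operator on a space $M$ of finite dimension $D$, and let $\pi:M\to\mathbb K^d$ be a linear surjection with $\pi Z=N\pi$. Let $\beta_t$ be symmetric bilinear forms on $M$ such that*
$$\beta_t(Zx,y)=\kappa\beta_t(x,Zy),\qquad \beta_t(x,y)\to[\pi x,\pi y].$$
*Given $\delta>0$, for all large $t$ there are an extension $N'$ of size $d'\le D$ and a linear surjection $\pi':M\to\mathbb K^{d'}$ such that*
$$\pi'Z=N'\pi',\qquad\beta_t(x,y)=[\pi'x,\pi'y],\qquad\|N'-N\|<\delta,\qquad\|\pi'-\pi\|<\delta.$$
*Here the norms are any fixed norms on $D\times D$ matrices and on linear maps $M\to\mathbb K^D$.*

*Proof.* By equivalence of norms, we may fix an inner product on $M$ and use Hilbert–Schmidt norms.

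*Step 1: shrinking the kernel.* The space $\ker\pi$ is $Z$-invariant and $Z$ is nilpotent. So there are coordinates $c:M\to\mathbb K^D$, the first $d$ of which are given by $\pi$, such that
$$cZc^{-1}=\begin{pmatrix}N&0\\ *&L\end{pmatrix}$$
with $L$ strictly lower triangular. Multiply coordinate $d+i$ by $\eta^i$ for each $i\ge1$. For a small fixed $\eta>0$, the new coordinates satisfy
$$\|cZc^{-1}-N\|<\delta,\qquad\|c-\pi\|<\delta.\tag{1}$$

*Step 2: diagonalizing the form.* In these coordinates the matrix of $\beta_t$ tends to $\operatorname{diag}(\sigma_1,\dots,\sigma_d,0,\dots,0)$. Complete squares in the first $d$ variables. This is a change of coordinates tending to the identity, after which the matrix is $\operatorname{diag}(\sigma_1,\dots,\sigma_d)\oplus C_t$ with $C_t\to0$. For large $t$, (1) still holds and $\|C_t\|\le1$.

Now diagonalize $C_t$ by an orthogonal or unitary change of the last $D-d$ coordinates. Over $\mathbb R$ this uses the spectral theorem. Over $\mathbb C$ it uses Takagi's factorization: for a complex symmetric $C$ there is a unitary $U$ with $U^{\mathsf T}CU$ diagonal and nonnegative. The two norms in (1) do not change. After reordering the last $D-d$ coordinates, we have
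$$\beta_t(x,y)=\sum_{i=1}^D\sigma_i\rho_i^2\,(cx)_i(cy)_i,$$
where $\rho_i=1$ for $i\le d$, $0<\rho_i\le1$ for $d<i\le d'$, and $\rho_i=0$ for $i>d'$.

*Step 3: normalizing.* Write $cZc^{-1}=(z_{ij})$. The hypothesis on $\beta_t$ says that
$$\sigma_i\rho_i^2z_{ij}=\kappa\sigma_j\rho_j^2z_{ji}.\tag{2}$$
In particular, $z_{ij}=0$ if $i\le d'<j$. Put
$$P=\operatorname{diag}(\rho_i),\qquad\pi'=Pc,\qquad N'=(\rho_iz_{ij}/\rho_j)_{i,j\le d'}.$$
Then $\pi'$ maps onto $\mathbb K^{d'}$, $\pi'Z=N'\pi'$, and $\beta_t(x,y)=[\pi'x,\pi'y]$. It follows that $N'$ is a model. Also $\|\pi'-\pi\|=\|P(c-\pi)\|<\delta$.

Finally, $N'_{ij}=z_{ij}$ for $i,j\le d$. For the other entries of $N'$, (2) gives
$$|N'_{ij}|^2=|z_{ij}|\,|z_{ji}|\le\tfrac12\big(|z_{ij}|^2+|z_{ji}|^2\big).$$
Summing over the entries gives $\|N'-N\|\le\|cZc^{-1}-N\|<\delta$. ∎

**Lemma 3.** *Let $N$ be a model of size $d\ge1$, let $v_0,\dots,v_m\in\mathbb K^d$, and put $g_{0,t}=1$. Assume one of the following.*

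1. *$\kappa=1$, $m=1$ and $g_{1,t}=e^{tf}$, where $0\ne f\in zR$.*
2. *$\kappa=1$, $m=1$ and $g_{1,t}=tz^d$.*
3. *$\kappa=-1$, $m=1$ and $g_{1,t}=e^{tf}$, where $f\in zR$ is neither even nor odd.*
4. *$\kappa=-1$, $g_{l,t}=e^{t(2^l-1)z}$, and $\mu(v_l,v_l)$ does not depend on $l$.*

*Given $\delta>0$, for all large integers $t$ there are an extension $N'$, of some size $d'$, and $x\in\mathbb K^{d'}$ such that*
$$\|N'-N\|_w<\delta,\qquad\|g_{l,t}(N')x-v_l\|_1<\delta\quad(0\le l\le m).$$

*Proof.* We first find families $(\varphi_t)$ and $(\chi_{i,t})$, $1\le i\le d$, such that for all $l,k,i$,
$$g_{l,t}\,g_{k,t}^*\,\varphi_t\to\mu(v_l,v_k),\qquad g_{l,t}\,\chi_{i,t}\to\mu(v_l,e_i).\tag{3}$$
Here $e_1,\dots,e_d$ is the standard basis.

In cases 1, 3 and 4, Lemma 1 gives the $\chi_{i,t}$ directly. It also gives $\varphi_t$, because equal exponents in (3) have equal targets:

- In case 1 the exponents are $0,f,2f$, and $\mu(v_0,v_1)=\mu(v_1,v_0)$.
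- In case 3 the exponents $0,f,f^*,f+f^*$ are distinct.
- In case 4 the numbers $2^l-2^k$ with $l\ne k$ are distinct and nonzero. The targets with $l=k$ agree by assumption.

In case 2, given $\psi_0,\psi_1,\psi_2\in\mathcal D_d$, define $\xi_t\in\mathcal D_{3d}$ by $\xi_t(z^{ld+j})=t^{-l}\psi_l(z^j)$ for $0\le j<d$ and $l=0,1,2$. Then $(tz^d)^l\xi_t\to\psi_l$ for each $l$. This gives both kinds of family.

Applying $*$ to (3) shows that $\varphi_t^*$ satisfies the same conditions as $\varphi_t$. By averaging, we may assume $\varphi_t^*=\varphi_t$.

Choose $n\ge d$ so that all these families lie in $\mathcal D_n$. Let
$$M=(R/z^nR)^{m+1}\oplus(R/z^nR)^d,$$
and let $Z$ be multiplication by $z$. For $a=(p_0,\dots,p_m;q_1,\dots,q_d)\in M$, put
$$P_t=\sum_lp_l\,g_{l,t},\qquad Q=\sum_iq_i(N)e_i,\qquad\pi a=\sum_lp_l(N)v_l+Q.$$
The map $\pi$ is onto and $\pi Z=N\pi$. Using tildes for a second element $\tilde a$, define
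$$\beta_t(a,\tilde a)=\varphi_t(P_t\tilde P_t^*)+\sum_i\chi_{i,t}\big(P_t\tilde q_i^*+\tilde P_tq_i^*\big)+[Q,\tilde Q].$$
This form is symmetric, since $\varphi_t^*=\varphi_t$. It satisfies $\beta_t(Za,\tilde a)=\kappa\beta_t(a,Z\tilde a)$, since $z^*=\kappa z$. By (3), $\beta_t(a,\tilde a)\to[\pi a,\pi\tilde a]$. So Lemma 2 gives $N'$ and $\pi'$ as close to $N$ and $\pi$ as we wish.

Let $u_l\in M$ have $p_l=1$ and all other components zero. Thus $\pi u_l=v_l$. The element $u_l-g_{l,t}u_0$ has $P_t=0$ and all $q_i=0$, so it is $\beta_t$-orthogonal to all of $M$. Since $\pi'$ is onto and $[\cdot,\cdot]$ is nondegenerate, this element lies in $\ker\pi'$. With $x=\pi'u_0$ we get $g_{l,t}(N')x=\pi'u_l$, which is as close to $v_l$ as we wish. ∎

The following lemma supplies the negative halves of our theorems.

**Lemma 4.** *Let $b\ne0$ be a continuous symmetric bilinear form on a topological vector space $X$.*

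*(a) Let $\mathcal T$ be a set of operators satisfying $b(Tx,y)=b(x,Ty)$. Then every set $\{(Tx,Ty):T\in\mathcal T\}$ lies in a proper closed subspace of $X\oplus X$.*

*(b) Suppose that $b(Bx,y)=-b(x,By)$, that the series $e^{\pm B}$ define mutually inverse operators, and that the forms $b(\cdot,\cdot)$ and $b(B\cdot,B\cdot)$ are linearly independent. Then $e^B$ is not supercyclic.*

*Proof.* (a) The functional $(u,v)\mapsto b(u,y)-b(x,v)$ vanishes on the set. If this functional is zero, then $b(x,\cdot)=0$. In that case every $Tx$ lies in the proper closed subspace $\{u:b(u,\cdot)=0\}$.

(b) Summing the series gives $b(e^Bx,y)=b(x,e^{-B}y)$. Hence $e^B$ preserves the linearly independent quadratic forms $b(x,x)$ and $b(Bx,Bx)$. For any $x$, some nontrivial combination of them vanishes at $x$. This nonzero continuous quadratic form then vanishes at every $\lambda e^{nB}x$. ∎

## 4. Proof of Theorem B

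Take $\kappa=-1$, $w_j=1$ and $0<\eta\le1$. All norms in this section are those of $\ell^p$. Let $(v_k)$ be a dense sequence of finitely supported vectors.

We construct successive extensions $N_k$ of size $d_k$, vectors $x_k\in\mathbb K^{d_k}$ and integers $n_k$. Start with $d_0=1$, $N_0=0$, $x_0=0$ and $n_0=0$.

At step $k\ge1$, pad $N_{k-1}$ with zeros to a model $N$ of size $d\ge k$ with $v_k\in\mathbb K^d$. Let $\sigma$ be its list of signs, and form the model $\tilde N=N\oplus N\oplus N$.

- Over $\mathbb R$, give it the signs $(\sigma,\sigma,-\sigma)$ and put $u_k=(v_k,x_{k-1},v_k)$.
- Over $\mathbb C$, put $u_k=(v_k,x_{k-1},iv_k)$.

In both cases the contributions of the first and third blocks cancel, so $\mu(u_k,u_k)=\mu(x_{k-1},x_{k-1})$.

Put $\delta_k=\eta2^{-k}e^{-2n_{k-1}}$. Case 4 of Lemma 3, with $m=1$, gives $N_k$, $x_k$ and $n_k>n_{k-1}$ such that
$$\|N_k-\tilde N\|<\delta_k,\qquad\|x_k-x_{k-1}\|<\delta_k,\qquad\|e^{n_kN_k}x_k-u_k\|<\delta_k.$$
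Since $\|\tilde N\|=\|N_{k-1}\|$, we have $\|N_k\|\le\eta$ for all $k$. Also $\|x_k\|\le1$.

The matrix $\tilde N$ agrees with $N_{k-1}$ on $\mathbb K^{d_{k-1}}$. Hence $(N_k)$ converges on finitely supported vectors, and so converges strongly to an operator $A$ with $\|A\|\le\eta$. The vectors $x_k$ converge to some $x$. Put $r_k=\sum_{j>k}\delta_j\le2^{-k}e^{-2n_k}$. Then
$$\|x-x_k\|\le r_k,\qquad\|(A-N_k)y\|\le r_k\|y\|\quad(y\in\mathbb K^{d_k}).$$

The space $\mathbb K^{d_k}$ is $N_k$-invariant. So the identity $A^j-N_k^j=\sum_{i<j}A^i(A-N_k)N_k^{j-1-i}$ gives $\|(A^j-N_k^j)x_k\|\le jr_k$. For $T=e^A$ it follows that
$$\|T^{n_k}x-u_k\|\le e^{n_k}r_k+n_ke^{n_k}r_k+\delta_k\le2^{1-k}.$$

Let $v\in\ell^p$, and choose a subsequence along which $v_k\to v$ in norm. The vector $u_k-v_k$ vanishes in its first $k$ coordinates and has norm at most $1+\|v_k\|$. Since $p>1$, it tends weakly to $0$ along the subsequence. Thus $T^{n_k}x\to v$ weakly along the subsequence.

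Since $p\le2$, the form $[\cdot,\cdot]$ defined by the whole sequence of signs is continuous and nondegenerate on $\ell^p$. The operator $A$ is skew-symmetric for it. If $[\cdot,\cdot]$ and $[A\cdot,A\cdot]$ were linearly dependent, $A^2$ would be a scalar. Every orbit of $T$ would then lie in a subspace of dimension at most two, contradicting weak density. By Lemma 4(b), $T$ is not supercyclic. Finally, $\|T-I\|\le e^\eta-1$. ∎

## 5. Matrices with arbitrarily fast decay

To work on arbitrary spaces, we replace the two extra copies of $N$ above by blocks of very small norm.

**Lemma 5.** *Let $N$ be a model of size $d\ge1$, let $x,v\in\mathbb K^d$, and let $k\ge1$ and $\delta>0$. There are an extension $N'$ with $\|N'-N\|_w<\delta$ and vectors $y_1,\dots,y_k$ in it such that, in this extension, $\mu(u,u)=\mu(x,x)$ for every $u$ in*
$$\Sigma(v;y_1,\dots,y_k)=\Big\{v+\sum_ic_iy_i:\ c\in\mathbb R^k,\ \sum_ic_i^2=1\Big\}.$$

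*Proof.* Let $\nu=\mu(x,x)-\mu(v,v)$, so that $\nu^*=\nu$. Apply Lemma 2 to the model of size $0$, with $M=R/z^dR$, $Z$ multiplication by $z$, and $\beta_t(f,h)=t^{-1}\nu(fh^*)$. We obtain a model $N_1$ of size at most $d$ and of arbitrarily small norm. The vector $y=\sqrt t\,\pi'(1)$ satisfies $\mu(y,y)=\nu$.

Let $N'$ be the direct sum of $N$ and $k$ copies of $N_1$, and let $y_i$ be $y$ placed in the $i$-th copy. The size of $N'$ is at most $(k+1)d$, so $\|N'-N\|_w<\delta$ if $N_1$ is small enough. For $u$ as in the statement, $\mu(u,u)=\mu(v,v)+\sum_ic_i^2\nu=\mu(x,x)$. ∎

**Proposition 6.** *For any weights $w_j\ge1$ and either value of $\kappa$, there are signs $(\sigma_i)_{i\ge1}$, a matrix $A$ with $\|A\|_w\le1$, and $x\in\ell^1$ with the following properties. The operator $A$ is quasinilpotent on $\ell^1$ and satisfies $[A\xi,\zeta]=\kappa[\xi,A\zeta]$. Moreover:*

- *if $\kappa=1$, then $x$ is hypercyclic for $I+A$ and $e^A$, and $(0,\infty)$-supercyclic for $A$;*
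- *if $\kappa=-1$, then $x$ is hypercyclic for $I+A$ and $\exp(e^A-I)$, and weakly hypercyclic for $e^A$.*

*Proof.* Let $\mathcal E$ be the Banach space of pairs $(A,x)$ with norm $\|A\|_w+\|x\|_1$. A *state* is a model together with a vector in it. Call an open set $\mathcal U\subset\mathcal E$ *accessible* if, arbitrarily close to each state $(N,x)$, there is a state $(N',x')\in\mathcal U$ whose model extends $N$.

Any sequence $(\mathcal U_k)$ of accessible sets has a common point with the required symmetry and with $\|A\|_w\le1$. To see this, start from the zero state and the closed unit ball. At step $k$, pad the current model to size at least $k$. Extend it to a state lying in $\mathcal U_k$ and in the interior of the previous ball. Then choose a closed ball about this state, of radius at most $2^{-k}$, contained in both sets. The centres converge to a point of every $\mathcal U_k$. Signs never change once chosen, so the identities $\sigma_ia_{ij}=\kappa\sigma_ja_{ji}$ pass to the limit.

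Let $(v_k)$ be a dense sequence of finitely supported vectors in $\ell^1$. For each $k$, consider the following conditions on $(A,x)$.

1. $\|A^n\|_{\ell^1\to\ell^1}<k^{-n}$ for some $n\ge1$.
2. $\|h(A)^nx-v_k\|_1<1/k$ for some $n$. We impose this separately for $h=1+z$ and $h=e^z$ if $\kappa=1$, and for $h=1+z$ and $h=\exp(e^z-1)$ if $\kappa=-1$.
3. (Only if $\kappa=1$.) $\|\lambda A^nx-v_k\|_1<1/k$ for some $\lambda>0$ and some $n$.
4. (Only if $\kappa=-1$.) There are $y_1,\dots,y_k\in\ell^1$ and a finite set $F\subset\mathbb N$ such that each point of $\Sigma(v_k;y_1,\dots,y_k)$ is at distance less than $1/k$ from $\{e^{nA}x:n\in F\}$.

These conditions are open; for the last one, this uses the compactness of $\Sigma$. To check accessibility, first pad the model so that it contains $v_k$.

Condition 1 holds for every state. Condition 2 is accessible by cases 1 and 3 of Lemma 3, since $\log(1+z)$ and $e^z-1$ are neither even nor odd. Condition 3 is accessible by case 2. For condition 4, apply Lemma 5. Then apply case 4 of Lemma 3, with $x$ as the initial vector and a finite $1/(2k)$-net of $\Sigma$, contained in $\Sigma$, as the other vectors.

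Take $(A,x)$ satisfying all the conditions. Conditions 1–3 give quasinilpotence and the assertions about norm density.

It remains to prove weak density when $\kappa=-1$. Let $v\in\ell^1$, let $\phi_1,\dots,\phi_r$ be functionals of norm at most $1$, and let $\delta>0$. Choose $k>2r$ with $\|v_k-v\|_1+1/k<\delta$, and take $y_1,\dots,y_k$ from condition 4. The equations $\phi_s(\sum_ic_iy_i)=0$ are at most $2r$ real linear conditions on $c\in\mathbb R^k$, so they have a solution of length one. Condition 4 now gives $n$ such that $|\phi_s(e^{nA}x-v)|<\delta$ for all $s$. ∎

## 6. Proofs of Theorems A and C and of the Corollary

We use the following result of Bonet and Peris [BoP, Lemma 2].

> If $X$ is a separable infinite-dimensional Fréchet space not isomorphic to $\mathbb K^{\mathbb N}$, there are a sequence $x_j\to0$ with dense span in $X$ and an equicontinuous sequence of functionals $f_j$ such that $f_i(x_j)=0$ for $i\ne j$ and $c_j:=f_j(x_j)\in(0,1]$.

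**Proof of Theorems A and C.** Apply Proposition 6 with $w_j=C/c_j$, where $C\ge1$. Take $\kappa=1$ for Theorem A and $\kappa=-1$ for Theorem C. Define
$$J:\ell^1\to X,\quad J\xi=\sum_j\xi_jx_j,\qquad\qquad L:X\to\ell^1,\quad Ly=\sum_j\frac{f_j(y)}{c_j}Ae_j.$$
The map $J$ is continuous and has dense range. The map $L$ is continuous, because the $f_j$ are equicontinuous and $\sum_j\|Ae_j\|_1/c_j\le1/C$. Also $LJ=A$.

Put $B=JL$. Then $BJ=JA$, $LB=AL$, and $B^n=JA^{n-1}L$ for $n\ge1$. Hence, for an entire function $g=g(0)+zg_1$, the series $g(B)$ converges to $g(0)I+Jg_1(A)L$. This calculus is multiplicative, and
$$g(B)J=Jg(A).$$
The map $J$ sends dense sets to dense sets, and weakly dense sets to weakly dense sets. So all the density assertions of Proposition 6 pass from $A$ to $B$.

If $X$ is a Banach space, the formula for $B^n$ shows that $B$ is quasinilpotent. It is nuclear, with nuclear norm at most $\|J\|\sup_j\|f_j\|/C$.

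Define $b(x,y)=[Lx,Ly]$. This form is continuous and symmetric, and $b(Bx,y)=\kappa b(x,By)$. Moreover,
$$b(J\xi,J\zeta)=\kappa[A^2\xi,\zeta],\qquad b(BJ\xi,BJ\zeta)=[A^4\xi,\zeta].$$
No nonzero polynomial annihilates $A$, because $I+A$ is hypercyclic on $\ell^1$. Therefore $b$ and $b(B\cdot,B\cdot)$ are linearly independent.

For $\kappa=1$, apply Lemma 4(a) to $\mathcal T=\{g(B):g\text{ entire}\}$. This proves Theorem A. For $\kappa=-1$, Lemma 4(b) proves Theorem C. ∎

For $\kappa=1$, the same proof shows that $(e^{sB})_{s\ge0}$ is a hypercyclic semigroup that is not weakly mixing. On a Banach space it is uniformly continuous.

**Proof of the Corollary.** Theorems A and C give (1)⇒(3) and (2)⇒(3). On $\mathbb K^{\mathbb N}$ the weak topology is the original topology, so (3)⇒(2).

The implication (3)⇒(1) is known (see [HL]); here is a proof for both fields. Let $T$ be hypercyclic on $\mathbb K^{\mathbb N}$. No nonzero finite-dimensional space carries a hypercyclic operator, so $T^*$ has no nonzero finite-dimensional invariant subspace. Thus $T^*$ makes the dual space a torsion-free $\mathbb K[z]$-module.

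A finite-dimensional subspace $F$ of the dual generates a free submodule. Comparing degrees in that submodule gives $F\cap(T^*)^nF=\{0\}$ for large $n$. Since $T^*$ is injective, for such $n$ the values of the functionals in $F$ at $x$ and at $T^nx$ can be prescribed independently. Hence $T$ is mixing, and in particular weakly mixing. ∎

## 7. Proof of Theorem D

**(2)⇒(1).** Let $x$ have a dense orbit, and choose $g_n$ with $\pi(g_n)x\to0$. By the uniform boundedness principle, the operators $\pi(g^{-2})$ are uniformly bounded. Therefore
$$y_n:=\pi(g_n^{-1})x=\pi(g_n^{-2})\pi(g_n)x\to0.$$
For $a,a'\in G$, the vectors $\pi(a)x+\pi(a')y_n$ tend to $\pi(a)x$, while their images under $\pi(g_n)$ tend to $\pi(a')x$. So for any nonempty open sets $U,V$, we have $\pi(g_n)U\cap V\ne\emptyset$ for all large $n$. Thus $\pi\oplus\pi$ is topologically transitive, and Baire's theorem gives a dense orbit.

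**Counterexamples when (2) fails.** Suppose first that there is a nonzero continuous homomorphism $\chi:G\to\mathbb R$. Rescale it so that $1\in\chi(G)$, and put $\pi(g)=e^{\chi(g)B}$ with $B$ from Theorem A. This representation has a dense orbit, and $\pi\oplus\pi$ has none by Lemma 4(a). This works on every separable infinite-dimensional Banach space.

Suppose next that there is no such $\chi$. The structure theorem writes $G\cong\mathbb R^n\times G'$, where $G'$ has a compact open subgroup. Here $n=0$. The quotient by that subgroup is countable and discrete. It is a torsion group, since it has no nonzero homomorphism to $\mathbb R$, and it has infinitely many squares, since (2) fails. So we may assume that $G$ is a countable discrete torsion group with infinitely many squares.

Enumerate $G$. Also list the elements of the group algebra $\mathbb K[G]$ with rational (or Gaussian rational) coefficients as $(v_k)$, each one infinitely often. We construct increasing finite subgroups $G_k$, compatible Hilbert norms on $\mathbb K[G_k]$, and compatible linear functionals $\varphi$, such that the bilinear form $(f,\tilde f)\mapsto\varphi(f\tilde f)$ has norm less than $2$. Start with $G_0=\{1\}$ and $\|1\|=\varphi(1)=1$.

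At step $k$, put $H=G_{k-1}$. Let $v=v_k$ if $v_k\in\mathbb K[H]$, and $v=0$ otherwise. Choose $g$ with $g^2\notin H$. Let $G_k$ be generated by $H$, $g$ and the $k$-th element of $G$. Choose representatives $1,g,h_2,\dots,h_s$ of the cosets of $H$ in $G_k$, with $h_2=g^2$. Each $f\in\mathbb K[G_k]$ can be written uniquely as
$$f=f_0+(g-v)f_1+\sum_{i\ge2}h_if_i,\qquad f_i\in\mathbb K[H].$$
For a large constant $C$, put
$$\|f\|^2=\|f_0\|^2+k^{-2}\|f_1\|^2+C^2\sum_{i\ge2}\|f_i\|^2.$$
Extend $\varphi$ by setting, for $f\in\mathbb K[H]$,
$$\varphi(gf)=\varphi(vf),\qquad\varphi(g^2f)=\varphi(v^2f),\qquad\varphi(h_if)=0\quad(i\ge3).$$

Then $\varphi$ vanishes on $(g-v)\mathbb K[H]$ and on $(g-v)^2\mathbb K[H]$. Hence
$$\varphi(f\tilde f)=\varphi(f_0\tilde f_0)+O(1/C)\,\|f\|\,\|\tilde f\|,$$
and for large $C$ the form still has norm less than $2$. Multiplication by an element of $H$ has the same norm on $\mathbb K[G_k]$ as on $\mathbb K[H]$. Finally, $\|g-v\|=1/k$.

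So $G$ acts by bounded operators on the Hilbert space completion of $\mathbb K[G]$, and the orbit of $1$ is dense. These operators are symmetric for the nonzero bounded form $\varphi(f\tilde f)$. Lemma 4(a) finishes the proof. ∎

## 8. Proof of Theorem E

Since $I+B$ is hypercyclic, $B^*$ has no eigenvalues. In particular, $B$ has dense range. Let $b$ be the form from Section 6, and choose $u_0$ with $b(u_0,\cdot)\ne0$.

The bounded map $y\mapsto(b(B^ju_0,y))_{j\ge0}$ from $X$ to $c_0$ has dense range. Indeed, if a nonzero $a\in\ell^1$ annihilated the range, then $b(u_0,\cdot)$ would vanish on the range of $\sum_ja_jB^j$. As $B$ is quasinilpotent, this operator is a power of $B$ times an invertible operator. So its range is dense, a contradiction.

Approximating $(1,0,0,\dots)$ and using $\sup_j\|B^j\|<\infty$, we find nonempty open sets $U,V$ such that
$$|b(u,v)-1|<\eta/3,\qquad|b(B^ju,v)|<\eta/3\qquad(u\in U,\ v\in V,\ j\ge1).$$
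Put $\Lambda_n=\{\lambda:\lambda B^nU\cap V\ne\emptyset\}$. These sets do not contain $0$, since $0\notin V$.

Suppose $\lambda B^nu=v$ and $\lambda'B^mu'=v'$, with $u,u'\in U$, $v,v'\in V$ and $n\ge m$. Computing $\lambda\lambda'b(B^nu,u')$ in two ways gives
$$\frac{\lambda'}{\lambda}=\frac{b(B^{n-m}u,v')}{b(u',v)}.$$
Hence $|\lambda'/\lambda-1|\le\eta$ if $n=m$, and $|\lambda'/\lambda|\le\eta$ if $n>m$.

Choose one point from each nonempty $\Lambda_n$, and list these points in order as $\lambda_1,\lambda_2,\dots$. The resulting set $\Gamma$ misses every $\Lambda_n$.

Suppose that $x$ were $\Gamma$-supercyclic, and take $\gamma\in\Gamma$ and $m$ with $\gamma B^mx\in U$. Then $\gamma\neq0$, since $0\notin U$. The operator $\gamma B^m$ commutes with $B$ and has dense range, so $\gamma B^mx$ is again $\Gamma$-supercyclic. Its $\Gamma$-orbit meets $V$, so $\Gamma$ meets some $\Lambda_n$, a contradiction.

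Finally, since $\eta\le1/4$, the removed discs lie in disjoint annuli centred at $0$, and none of them contains $0$. Thus $0\in\Gamma$ and every circle centred at $0$ meets $\Gamma$. ∎
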